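\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbf L}
\newcommand{\Lc}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\Oc}{\mathcal O}
\newcommand{\N}{\mathcal N}
\newcommand{\Pot}{\mathcal P}
\newcommand{\nn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}

\title{The linear Landau equation from Newton's laws\\ in the weak-coupling limit for generic potentials}
\author{Claude}
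\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a tagged particle in a three-dimensional gas of identical interacting particles at equilibrium, in the weak-coupling scaling. The dynamics is Newtonian, with no noise and no truncation of the BBGKY hierarchy. We prove that for a generic pair potential, in the sense of Baire, the velocity of the tagged particle converges along a sequence $\eps_j\to0$ to the Landau diffusion, for all kinetic times. The potential is smooth, decays exponentially and does not depend on $\eps$. We first show that an arbitrarily weak noise in the velocities suffices for the limit. We then show that the gas produces such a noise by itself after an arbitrarily small change of the potential.
\end{abstract}

\tableofcontents

\section{Introduction}

Whether the Landau equation follows from Newton's laws in the weak-coupling limit is a long-standing question \cite{Sp80,BPS}. Even its linear form, which concerns a tagged particle in an interacting gas at equilibrium, has remained open. In this paper we answer the linear question for generic pair potentials, along a sequence of values of the scaling parameter.

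Let us describe the scaling. In macroscopic units there are $\eps^{-3}$ particles per unit volume, and the pair potential is $\eps^{1/2}\Phi(x/\eps)$. We use microscopic units and write $\delta=\eps^{1/2}$. The particles $z_j=(x_j,v_j)$, $0\le j\le n$, move on a torus of side $L$. To fit $\Phi$ on the torus we set $\Phi_L(x)=\chi(x/L)\Phi(x)$, where $0\le\chi\le1$ is a fixed smooth radial function, equal to one for $|x|\le\frac13$ and supported in $|x|<\frac12$. The equations of motion are
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=F_i:=-\delta\sum_{j\ne i}\nabla\Phi_L(x_i-x_j).
\end{equation}
The only randomness is in the initial state $Z=(z_0,\dots,z_n)$, which has the Gibbs distribution
\begin{equation}\label{gibbs}
\mu(dZ)=\frac1{\mathcal Z\,n!}\exp\Big(-\delta\sum_{i<j}\Phi_L(x_i-x_j)\Big)\prod_{j=0}^nM(v_j)\,dz_j,\qquad n\ge0 .
\end{equation}
Here $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. Particle $0$ is tagged, and $V(t)=v_0(t/\eps)$ is its velocity on the kinetic time scale. Its distribution is expected to obey the linear Landau equation
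\begin{equation}\label{landau}
\partial_tu=\nabla\cdot\big(A_\Phi(\nabla u+vu)\big),\qquad A_\Phi=a_\Phi*M,
\end{equation}
where, with $\hat\Phi(k)=\int\Phi(x) e^{-ik\cdot x}dx$,
\begin{equation}\label{kernel}
a_\Phi(w)=\frac{\pi}{(2\pi)^3}\int k\otimes k\,|\hat\Phi(k)|^2\,\delta_0(k\cdot w)\,dk .
\end{equation}
For radial $\Phi$ this is a multiple of $|w|^{-1}(I-w\otimes w/|w|^2)$. The matrix $A_\Phi$ and all its derivatives are bounded by $\|\Phi\|^2_{H^{1/2}}$, so $H^{1/2}$ is the natural space for the potential.

Earlier results on the kinetic time scale either simplify the dynamics or lower the density. Bobylev, Pulvirenti and Saffirio \cite{BPS} proved consistency of the weak-coupling limit. Vel\'azquez and Winter \cite{VW} and Winter \cite{W} obtained the nonlinear equation, for short times and near equilibrium, from the hierarchy truncated at pair correlations. In the mean-field scaling, Duerinckx and Saint-Raymond \cite{DS} treat the full dynamics for times much shorter than the kinetic one. Duerinckx and Le Bihan \cite{DLB} reach the kinetic time for a truncated linear hierarchy with a velocity noise. Fixed scatterers are treated in \cite{KP,DGL}. Bodineau and Le Bris \cite{BLB} derive \eqref{landau} in dimension at least four when the background particles do not interact with each other. For interacting particles, linear and linearized Landau equations have been obtained at low density \cite{Cat,LB}, where the number of encounters per particle grows very slowly. The long-time derivations of the Boltzmann equation \cite{DHM,DJW,OAI} also concern low density. In \eqref{newton} the density is of order one, and each particle meets about $\eps^{-1}$ others per kinetic time.

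Let $\Pot$ be the closure of the set of even nonnegative functions in $C_c^\infty(\R^3)$ with respect to the norm
\[
\sup_x e^{|x|}|\Phi(x)|+\|\Phi\|_{H^{1/2}}
\]
together with locally uniform convergence of all derivatives. It is a complete metric space of smooth, exponentially decaying potentials. For a matrix field $A$ we write $\Lc_A\psi=M^{-1}\nabla\cdot(MA\nabla\psi)$. Our main result is the following.

\begin{theorem}\label{main}
\emph{(i)} There is a set $\mathcal G\subset\Pot$, which is a countable intersection of open dense sets, with the following property. For every $\Phi\in\mathcal G$ there are $\eps_j\to0$ and $L_j\ge\eps_j^{-2}$ such that, under \eqref{newton}--\eqref{gibbs}, the finite-dimensional distributions of $(V(t))_{t\ge0}$ converge to those of the stationary diffusion with generator $\Lc_{A_\Phi}$.

In particular, let the initial law be $g(v_0)\mu$, with $g\ge0$ bounded and $\int gM=1$. Then for every $t\ge0$ the law of $V(t)$ converges weakly to the solution of \eqref{landau} with initial datum $gM$.

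\emph{(ii)} For every compactly supported $\phi\in\Pot$ there are potentials $\Phi^\eps\to\phi$ in $\Pot$ and $L_\eps\ge\eps^{-2}$ for which the same conclusions hold in the full limit $\eps\to0$, with coefficient $A_\phi$.
\end{theorem}

To our knowledge this is the first derivation of a Landau equation from the Newtonian dynamics of an interacting gas in the weak-coupling scaling. It does not settle the whole conjecture. The equation is linear, and there is no rate. For a fixed potential we obtain convergence only along a sequence. Moreover, the potentials that we construct have very large derivatives far from the origin, and we use this. For a prescribed compactly supported potential the problem remains open.

We now explain the difficulty. After a time $\delta^{-2/3}$ the accumulated deflections displace a particle by the range of the potential. From then on nearby trajectories are expected to separate exponentially. Comparisons of trajectories therefore stop long before the kinetic time $\delta^{-2}$; see the discussion in \cite{BLB}.

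In the first part of the proof we add a velocity noise of strength $\eta\delta^2$, with $\eta>0$ arbitrarily small. This noise is weaker than the collisions at every scale, and we use it only through its Dirichlet form. We compare the solution of the Kolmogorov equation with and without one extra particle. The difference solves a linear equation whose source is a velocity gradient. A particle that is going to meet the tagged one must have its velocity in a thin cone. This makes the contribution of the distant past small, up to times somewhat beyond $\delta^{-2/3}$. Stopping at a time $T$ leaves a boundary term, which by scaling has the same size as the main term for every $T\ge\delta^{-2/3}$. However, different scales $T$ use disjoint regions of phase space. Among the $|\log\delta|$ available scales we find one for which the boundary term is small. This is the subject of Section~\ref{sec:est}.

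In the second part, Section~\ref{sec:remove}, we remove the noise. We add to the potential many tiny bumps at a large distance from the origin. Through them each particle exchanges small amounts of momentum with remote particles, which act on it as a heat bath.

Several ingredients have predecessors. The use of a weak noise goes back to Olla, Varadhan and Yau \cite{OVY}. Removing one particle is central in \cite{BLB}, at the level of trajectories, and in the Glauber calculus of \cite{Du}. Section~\ref{sec:remove} adapts the arguments of Gallavotti \cite{Ga} and Desvillettes and Ricci \cite{DR} for the Lorentz gas. Lemma~\ref{average} uses a moment system as in hypocoercivity theory \cite{DMS}. The category argument is in the tradition of Oxtoby and Ulam \cite{OU}.

\section{Structure of the proof}

In this section we state the steps of the proof and deduce Theorem~\ref{main} from them.

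\subsection{Functional setting and notation}

Let $\phi\in\Pot$ be supported in the ball $B_R$, and let $L\ge\delta^{-2}$ with $\delta$ small. We write $\mu$ and $F_j$ for the Gibbs measure and the forces of $\phi$. Expectations $\E$ and norms $\|\cdot\|_p$ refer to $\mu$ and the stationary process. We put $A=A_\phi$, $\Lambda=|\log\delta|$ and $\nabla_j=\nabla_{v_j}$. Constants may depend on $\phi$, $\eta$ and the test functions, but not on $\delta$ or $L$. A quantity is \emph{negligible} if it is $O(\delta^p)$ for all $p$. A random variable is \emph{moderate} if each of its moments is bounded uniformly.

Let $\beta(x)=\exp(-1/(1-|x|^2))\one_{|x|<1}$ and $B=A_\beta=c\nabla^2(|\cdot|*M)$. Then $c\jb v^{-3}\le B\le C$ and $Bv=-\dv B$, and both $B$ and $B^{1/2}$ have bounded derivatives. For $\eta\in(0,1]$ the \emph{noisy dynamics} has the generator
\[
\LL=\sum_j\big(v_j\cdot\nabla_{x_j}+F_j\cdot\nabla_j\big)+\gamma\sum_j\Lc_B^{(j)},\qquad\gamma=\eta\delta^2 .
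\]
It preserves $\mu$. Its adjoint $\LL^*$ is obtained by changing the sign of the first sum, and
\[
-\operatorname{Re}\E[\bar u\,\LL u]=\gamma\D(u),\qquad \D(u)=\E\sum_j\nabla_j\bar u\cdot B(v_j)\nabla_ju .
\]
The resolvents used below are bounded, and smooth for each $n$ by H\"ormander's theorem. Integrations by parts are justified by cutting off large velocities.

\begin{definition}
Given $g_0,\dots,g_k\in C_c^\infty(\R^3)$ and $s_1,\dots,s_k>0$, the corresponding \emph{Laplace moment} of a process $V$ is $\E\prod_{l=0}^kg_l(V(t_l))$. Here $t_0=0$, and the increments $t_l-t_{l-1}$ are exponential variables with rates $s_l$, independent of each other and of $V$.
\end{definition}

The operator $\Lc_{A}$, and likewise $\Lc_{A+\eta B}$, is essentially self-adjoint on $C_c^\infty\subset L^2(M)$, since its coefficients are smooth, bounded and positive definite (or zero). Hence the Laplace moments of the stationary diffusion depend continuously on the coefficient matrix in $C^1_b$.

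Under $\mu$ the velocities are independent Maxwellians, independent of the positions. As $\phi\ge0$, the untagged particles are stochastically dominated by a Poisson process of intensity $M\,dz$ \cite{GK}. So the number $n_j$ of particles within distance $2R$ of $x_j$ has all exponential moments.

We now add a particle $z=(x,v)$ to a configuration $Z$. Let
\[
\nu(dZ,dz)=\mu(dZ)\,\varpi(Z,x)M(v)\,dz,\qquad\varpi=\exp\Big(-\delta\sum_{j\ge0}\phi(x_j-x)\Big).
\]
It follows directly from \eqref{gibbs} that
\begin{equation}\label{gnz}
\E\sum_{j\ge1}f(Z\setminus z_j,z_j)=\nu[f].
\end{equation}
Let $\LL^+$ and $P_t$ be the generator and semigroup of the noisy dynamics of $(Z,z)$, in which $z$ is an ordinary particle. The measure $\nu$ is stationary, and symmetric under the exchange of $z$ and $z_0$. For a function $u(Z)$ we set $u^+(Z,z)=u(Z\cup z)$. We write
\[
y=x-x_0,\quad w=v-v_0,\quad\zeta=\operatorname{dist}(w,\R y),\quad\C=\{|y|\le R\},\quad\nu_\C=\one_\C\,\nu ,
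\]
and similarly $y_j=x_j-x_0$, $w_j=v_j-v_0$. The symbol $\nn$ denotes an arbitrary fixed power of $\jb v+\sum_{|x_j-x|\le R}\jb{v_j}$.

Let $X$ be a functional of the path and surroundings of one of the two particles $z_0,z$. By \eqref{gnz}, symmetry and H\"older's inequality,
\begin{equation}\label{transfer}
\|X\|_{L^p(\nu_\C)}\lesssim\|X\|_{p'}\qquad(p<p'),
\end{equation}
where on the right $X$ is evaluated for the tagged particle. The same holds with $\C$ replaced by $\{|y+tw|\le R\}$. In particular $\nn$, evaluated at any time, is moderate under these measures.

The velocity increments over a time $t\ge1$ are $\delta t$ times a moderate variable. Call a path \emph{regular} if for $|t|,|t'|\le\delta^{-1}$ both particles have speed at most $\delta^{-0.01}$ and satisfy
\begin{equation}\label{regular}
|v(t)-v(t')|\le\delta^{0.999}(1+|t-t'|).
\end{equation}
Irregular paths have negligible $\nu_\C$-measure. In particular we may ignore winding around the torus.

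Finally, fix a smooth nonincreasing $\theta$ with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty)$, and the times
\[
T_0=\delta^{-1/2},\qquad T_1=\delta^{-2/3},\qquad T_2=\delta^{-0.67},\qquad T_3=\delta^{-0.672}.
\]

\subsection{Proof of the main result}

We need three statements. The first is proved in Subsection~\ref{sec:noisy} and Section~\ref{sec:est}, the second in Section~\ref{sec:remove}, and the third in the Appendix.

\begin{theorem}[Weak noise]\label{noisy}
Fix $\phi$ and $\eta$. As $\delta\to0$, uniformly in $L\ge\delta^{-2}$, each Laplace moment of $V(t)=v_0(t/\delta^2)$ under the noisy dynamics converges to that of the stationary diffusion with generator $\Lc_{A+\eta B}$.
\end{theorem}

\begin{theorem}[Removal of the noise]\label{remove}
Fix $\phi$, $\eta$, a sufficiently small $\delta$, finitely many Laplace moments and $\epsilon>0$. For all large $L$ there is an even nonnegative $U\in C_c^\infty(\{L/6<|x|<L/3\})$ with
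\[
\sup_x e^{|x|}U(x)\le\epsilon,\qquad\|U\|^2_{H^{1/2}}\le C_0\eta ,
\]
such that these moments differ by at most $\epsilon$ between the noisy dynamics for $\phi$ and the system \eqref{newton}--\eqref{gibbs} for $\phi+U$. The constant $C_0$ is absolute.
\end{theorem}

\begin{lemma}\label{laplace}
Consider a sequence of stationary processes with marginal $M$. Suppose that their Laplace moments converge to those of a stationary diffusion, for rational rates and for $g_l$ in a fixed countable subset of $C_c^\infty$ that is dense in the uniform norm. Then their finite-dimensional distributions converge.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Enumerate the Laplace moments in Lemma~\ref{laplace}. Let $\mathcal G_m$ be the set of $\Phi\in\Pot$ for which there are $\delta<1/m$ and $L\ge\delta^{-4}$ with the following property: the first $m$ moments for \eqref{newton}--\eqref{gibbs} differ by less than $1/m$ from those of the diffusion with generator $\Lc_{A_\Phi}$.

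The set $\mathcal G_m$ is open. Indeed, for fixed $\delta$ and $L$ the Newtonian moments are continuous in $\Phi_L\in C^2$, by dominated convergence in $n$. The moments of the diffusion are continuous in $\Phi\in H^{1/2}$.

To see that $\mathcal G_m$ is dense, take a compactly supported $\phi\in\Pot$. Choose $\eta$ small, then $\delta$ small by Theorem~\ref{noisy}, and then $L$ and $U$ by Theorem~\ref{remove}. The potential $\phi+U$ is as close to $\phi$ in $\Pot$ as we wish, because $U$ vanishes on $B_{L/6}$. Also $A_{\phi+U}$ and $A_\phi+\eta B$ differ by $O(\sqrt\eta)$ in $C_b^1$. Hence $\phi+U\in\mathcal G_m$.

Now (i) follows from Lemma~\ref{laplace} with $\mathcal G=\bigcap_m\mathcal G_m$, which is dense by Baire's theorem. The statement about $g$ follows by approximating $g$ in $L^1(M)$. For each small $\eta$ the construction above works for \emph{all} sufficiently small $\delta$. Letting $\eta\to0$ and $m\to\infty$ slowly as $\delta\to0$ gives (ii).
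\end{proof}

\subsection{Proof of the limit with weak noise}\label{sec:noisy}

The starting point is the following formula for the mean force. Let $0<\lambda\le\delta^{2/3}$, and let $u$, $f$ be smooth functions, bounded uniformly in $\delta$, with
\begin{equation}\label{res}
(\lambda-\LL^*)u=\lambda f,\qquad h:=u^+-u .
\end{equation}
Let $\psi(v_0)$ satisfy $|\nabla\psi|\lesssim1$ and $|\nabla^2\psi|\lesssim\delta^{-2/3}$. Put $G=\nabla\phi(y)\cdot\nabla\psi(v_0)$, and let $G'$ be $G$ times an indicator function. For $T_0\le T\le T_3$ define
\begin{equation}\label{mdef}
m=\int_0^\infty e^{-\lambda t}\big[\theta(t/T_0)P_t(G-G')+\theta(t/T)P_tG'\big]\,dt,\qquad b=G-(\lambda-\LL^+)m .
\end{equation}
Thus $b$ consists of the terms in which the derivative falls on $\theta$. Finally let
\begin{gather}
K(y,v_0)=\frac1{(2\pi)^3}\int_0^\infty\theta(t/T_0)\int k\otimes k\,|\hat\phi(k)|^2e^{ik\cdot(y-tv_0)-t^2|k|^2/2}\,dk\,dt,\label{Kdef}\\
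\mathcal E=-\sum_{j\ge1}\big((\phi*\nabla\phi)(y_j)+K(y_j,v_0)v_j\big)\cdot\nabla\psi(v_0).\notag
\end{gather}
The $k$-integral in \eqref{Kdef} is $O(\jb t^{-5})$ in $L^\infty_y$ and $O(\jb t^{-7/2})$ in $L^2_y$. Hence $K(0,v_0)=A(v_0)+O(\delta^2)$. Since the $v_j$ are independent and centred, also $\|\mathcal E\|_2\lesssim1$.

\begin{lemma}[Mean force]\label{cavity}
In this setting,
\begin{align*}
\E[u\,F_0\cdot\nabla\psi]={}&\delta^2\,\E[u\,\Lc_A\psi]+\delta^2\,\E[u\,\mathcal E]+\delta\,\nu[hb]+\delta\lambda\,\nu[(f^+-f)m]\\
&+O\big(\delta^{2.24}\D(u)^{1/2}+\delta^3\big).
\end{align*}
\end{lemma}

Given a Laplace moment, let $\lambda_l=s_l\delta^2$, and define
\begin{equation}\label{ul}
u_0=1,\qquad(\lambda_l-\LL^*)u_l=\lambda_l\,g_{l-1}(v_0)\,u_{l-1}.
\end{equation}
The moment equals $\E[g_ku_k]$. The functions $u_l$ are bounded, and the energy identity gives $\D(u_l)\lesssim\lambda_l/\gamma\lesssim1$.

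\begin{lemma}[Boundary term]\label{boundary}
Let $u=u_l$, $\psi\in C_c^\infty$ and $G'=G\one_{|w|\ge\delta^{0.41}}$. There is $T\in[T_1,T_2]$ for which $\nu[hb]=o(\delta)$.
\end{lemma}

\begin{lemma}[Exchange term]\label{exchange}
For $u=u_l$ and $\psi\in C_c^\infty$ we have $\E[u\,\mathcal E]=o(1)$.
\end{lemma}

Lemmas~\ref{cavity} and \ref{boundary} are proved in Section~\ref{sec:est}, and Lemma~\ref{exchange} in the Appendix.

\begin{proof}[Proof of Theorem~\ref{noisy}]
Test \eqref{ul} with $\psi\in C_c^\infty$, and use $\LL\psi=F_0\cdot\nabla\psi+\gamma\Lc_B\psi$. Since $\nu[|m|]\lesssim T_2$, the term containing $f^+-f$ in Lemma~\ref{cavity} is $O(\delta^3T_2)=o(\delta^2)$. The three lemmas therefore give
\[
s_l\,\E[(u_l-g_{l-1}u_{l-1})\psi]=\E[u_l\,\Lc_{A+\eta B}\psi]+o(1).
\]
By essential self-adjointness, the weak limit points $\bar u_l$ of $\E[u_l\,|\,v_0]$ in $L^2(M)$ satisfy
\[
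\bar u_l=s_l(s_l-\Lc_{A+\eta B})^{-1}(g_{l-1}\bar u_{l-1}).
\]
This identifies the limit of $\E[g_ku_k]$ along any sequence with $\delta\to0$ and $L\ge\delta^{-2}$.
\end{proof}

\section{Estimates for the system with an added particle}\label{sec:est}

\subsection{Toolbox}

We begin with a bound on deflections, which is proved in the Appendix. Put
\[
d_T=\delta\sqrt T+\delta^{5/4}T,\qquad\rho_T=T^{-1}+d_T,\qquad r_T=\delta\sqrt T .
\]

\begin{lemma}\label{deflection}
For $T\ge1$ we have $\big\|\sup_{|t|\le T}|v_0(t)-v_0(0)|\big\|_6\lesssim d_T$.
\end{lemma}

The next lemma says that a pair which is going to meet at a time of order $T$ has its relative velocity close to the line $\R y$.

\begin{lemma}\label{cone}
Let $|G'|\lesssim\one_\C$, $1\le T\le T_3$ and $\bar b_T=\int_{T/20}^{20T}P_t|G'|\,dt$. Then
\[
\nu\big[\nn\,(1+\zeta/\rho_T)^{2.1}\,\bar b_T^2\big]\lesssim T .
\]
\end{lemma}

\begin{proof}
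Let $\Psi\ge0$ be a weight. Apply Jensen's inequality, expand the square of the time integral, and shift the earlier time to zero by stationarity. This gives
\begin{equation}\label{jensen}
\nu[\Psi\,\bar b_T^2]\lesssim\int_{T/20}^{20T}\nu_\C\big[\tau\,\Psi(-t)\big]\,dt .
\end{equation}
Here $\Psi(-t)$ is the weight at time $-t$, and $\tau$ is the time in $[0,20T]$ during which $G'\ne0$. Since $|y(0)|\le R$,
\begin{equation}\label{zeta}
\zeta(-t)\le\Big|w(-t)+\frac{y(-t)}t\Big|\le\frac Rt+\frac1t\int_0^t|w(-t)-w(-t')|\,dt'.
\end{equation}
Let $D=\sup_{|t|\le20T}|w(t)-w(0)|$. By Lemma~\ref{deflection} and \eqref{transfer}, $\|D\|_{L^{5.9}(\nu_\C)}\lesssim d_T$. Outside the event $\mathcal S=\{|w(0)|\le2D\}$ the pair separates monotonically in the direction of $w(0)$. Thus
\begin{equation}\label{contact}
\tau\lesssim|w(0)|^{-1}+T\one_{\mathcal S}.
\end{equation}
The first term lies in $L^p(\nu_\C)$ for $p<3$, so by H\"older's inequality it contributes $O(T)$ to \eqref{jensen}. For the second,
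\[
\nu_\C(\mathcal S)\lesssim\inf_{\ell>0}\big(\ell^3+(d_T/\ell)^{5.9}\big)\lesssim d_T^{1.98}.
\]
As $2.1/5.9+0.64<1$, we get
\begin{equation}\label{slowevent}
\nu_\C\big[\nn(-t)(1+D/d_T)^{2.1}\one_{\mathcal S}\big]\lesssim d_T^{1.26}.
\end{equation}
It remains to note that $Td_T^{1.26}\lesssim1$ for $T\le T_3$.
\end{proof}

The same proof shows that $\nu_\C[\tau]\lesssim1$.

\subsection{Proof of Lemma~\ref{cavity}}

\begin{proof}
By \eqref{gnz}, $\E[uF_0\cdot\nabla\psi]=\delta\nu[uG]+\delta\nu[hG]$. Expanding $\varpi$ to first order and using $\int\nabla\phi=\int\phi\nabla\phi=0$, we find
\begin{equation}\label{static}
\nu[uG]=-\delta\,\E\Big[u\sum_{j\ge1}(\phi*\nabla\phi)(y_j)\cdot\nabla\psi\Big]+O(\delta^2).
\end{equation}
Now subtract equation \eqref{res} for $Z$ from the same equation for $Z\cup z$. This gives
\[
\big(\lambda-(\LL^+)^*\big)h=\delta\sum_{j\ge0}\nabla\phi(x_j-x)\cdot\nabla_ju+\lambda(f^+-f).
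\]
Testing with $m$ yields
\begin{equation}\label{identity}
\nu[hG]=\nu[hb]+\lambda\nu[(f^+-f)m]+\delta\,\E\sum_{j\ge0}\nabla_ju\cdot W_j[m],
\end{equation}
where
\[
W_j[m]=\int\nabla\phi(x_j-x)\,m(Z,z)\,\varpi M\,dz .
\]
Put $\|W\|^2=\E\sum_j\jb{v_j}^3|W_j|^2$, so that $|\E\sum_j\nabla_ju\cdot W_j|\lesssim\D(u)^{1/2}\|W\|$. We claim that
\begin{equation}\label{Wclaim}
\|W[m]-W^0\|\lesssim\delta^{0.24},\qquad W_j^0=-K(y_j,v_0)\nabla\psi(v_0).
\end{equation}
Given this, we integrate by parts in $v_j$ in $\E\sum_j\nabla_ju\cdot W_j^0$. The term $j=0$ gives $\E[u\Lc_A\psi]+O(\delta^2\D(u)^{1/2})$. For $j\ge1$ the field $W_j^0$ does not depend on $v_j$. These terms, together with \eqref{static}, produce $\mathcal E$. This proves the lemma.

To prove \eqref{Wclaim} we use that, for every positive weight $\Psi$, the Cauchy--Schwarz inequality in $z$ gives
\begin{equation}\label{CS}
\|W[m']\|^2\lesssim\Big(\sup_{Z,x}\int\Psi^{-1}M\,dv\Big)\,\nu\big[\nn\,\Psi\,|m'|^2\big].
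\end{equation}
Write $m$ as $\int e^{-\lambda t}\theta(t/T_0)P_tG\,dt$ plus an integral over $T_0\le t\le2T$.

Split the latter into dyadic pieces $t\approx T'$, and take $\Psi=(1+\zeta/\rho_{T'})^{2.1}$. Then $\int\Psi^{-1}M\,dv\lesssim\rho_{T'}^2$. By Lemma~\ref{cone} these pieces contribute at most
\[
\sum_{T'}\rho_{T'}\sqrt{T'}\lesssim T_0^{-1/2}+\delta T_3+\delta^{5/4}T_3^{3/2}\lesssim\delta^{0.24}.
\]

For $t\le2T_0$ we compare $P_tG$ with $G_t^0=\nabla\phi(y+tw)\cdot\nabla\psi(v_0)$. We take $\Psi=(1+|y+tw|)^4$, for which $\int\Psi^{-1}M\,dv\lesssim\jb t^{-3}$. Along a path, let $\Delta=y(t)-y-tw$. Then
\[
|G(t)-G_t^0|\lesssim\big(|\Delta|+\delta^{-2/3}|v_0(t)-v_0|\big)\big(\one_{|y(t)|\le R}+\one_{|y+tw|\le R}\big).
\]
On both events $\Psi\lesssim1+|\Delta|^4$, which is moderate since $\delta t^2\lesssim1$. By Lemma~\ref{deflection} and \eqref{transfer}, the first factor is $O(\delta\jb t^{3/2}+\delta^{1/3}\jb t^{1/2})$ in $L^5$. So \eqref{CS} gives
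\[
\int_0^{2T_0}\|W[P_tG-G_t^0]\|\,dt\lesssim\delta T_0+\delta^{1/3}\Lambda .
\]
In the same way $\|W[G_t^0]\|\lesssim\jb t^{-3/2}$. Hence replacing $e^{-\lambda t}$ by $1$ costs $O(\lambda\sqrt{T_0})$. Replacing $\varpi$ by $1$ costs $O(\delta)$, because $(\varpi^{-1}-1)/\delta$ is moderate. After these replacements the field equals $W^0$ by Plancherel's identity, up to a negligible periodization error.
\end{proof}

\subsection{Diffusive bounds}

For $T\ge T_1$ the scale $d_T$ exceeds the diffusive scale $r_T$ by a power of $\delta$. We cannot afford this loss in the boundary term. We remove it by applying Lemma~\ref{cavity} on a short time scale, where $b$ is negligible.

\begin{lemma}\label{sharp}
For $T_1\le T\le T_2$ and $0\le t\le20T$ we have $\|v_0(t)-v_0(0)\|_{3.2}\lesssim r_T$.
\end{lemma}

\begin{proof}
Let $\mathbf e$ be an independent exponential time with rate $\lambda=1/T$. Put $r=r_T$ and $\Delta=v_0(\mathbf e)-v_0(0)$. By stationarity, $\omega(t)=\|v_0(t)-v_0(0)\|_{3.2}$ satisfies
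\begin{equation}\label{memoryless}
\omega(t)\le\E\,\omega(t+\mathbf e)+\E\,\omega(\mathbf e)\le(e^{\lambda t}+1)\,\E\,\omega(\mathbf e).
\end{equation}
So it suffices to bound $\|\Delta\|_{3.2}$.

The function $\varphi(\xi)=\E e^{i\xi\cdot\Delta}$ is real, by the symmetry $Z\mapsto-Z$. Let $u$ solve \eqref{res} with $f=e^{-i\xi\cdot v_0}$, and let $\psi=\bar f$. Then $\varphi=\E[u\psi]$. The energy identity and $\|u\|_2\ge|\varphi|$ give
\[
\D(u)\le\frac\lambda\gamma(\varphi-\varphi^2)\le\frac{1-\varphi}{\eta r^2}.
\]
Let $1\le X\le\delta^{-1/5}$ and $|\xi|\le\kappa:=2/(Xr)$, so that $\delta^{-0.46}\le\kappa\lesssim\delta^{-2/3}$. Apply Lemma~\ref{cavity} to $\psi/\kappa$, with $G'=G$ and with $T_3$ as the cutoff time in \eqref{mdef}. Here $f^+=f$, and $\nu[|b|]$ is negligible because of the factor $e^{-\lambda t}$. Since $\lambda(\varphi-1)=\E[u\LL\psi]$, we obtain, with $\tilde A=A+\eta B$,
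\[
1-\varphi(\xi)=r^2\,\E\big[\cos(\xi\cdot\Delta)\,\xi\cdot\tilde A(v_0(\mathbf e))\xi\big]+O\big(r^2\kappa+\delta^{0.24}r\kappa\sqrt{1-\varphi(\xi)}\big).
\]
This implies $1-\varphi\lesssim r^2\kappa^2$. Inserting this bound back, we get
\[
1-\varphi(\xi)=r^2\,\xi\cdot\Big(\int\tilde AM\Big)\xi+O\big(X^{-4}+\delta^{0.24}X^{-2}\big).
\]
The quadratic terms cancel in the identity
\[
\E(1-\cos\xi\cdot\Delta)^2=2(1-\varphi(\xi))-\tfrac12(1-\varphi(2\xi)).
\]
Averaging over $|\xi|\le1/(Xr)$ therefore gives
\[
\PP(|\Delta|>Xr)\lesssim X^{-4}+\delta^{0.24}X^{-2}.
\]
On the other hand $d_T\lesssim\delta^{-0.085}r$, so Lemma~\ref{deflection} gives $\PP(|\Delta|>Xr)\lesssim\delta^{-0.51}X^{-6}$ for all $X\ge1$. The geometric mean of $\delta^{0.24}X^{-2}$ and $\delta^{-0.51}X^{-6}$, with weights $0.69$ and $0.31$, is at most $X^{-3.24}$. For $X\ge\delta^{-1/5}$ the second bound alone is at most $X^{-3.45}$. Hence $\PP(|\Delta|>Xr)\lesssim X^{-3.24}$ for all $X\ge1$, which proves the lemma.
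\end{proof}

\begin{corollary}\label{sharpcone}
In Lemma~\ref{cone}, suppose that $T_1\le T\le T_2$ and that $G'=0$ for $|w|<\delta^{0.41}$. Then, for some $c>0$,
\begin{align}
\nu\big[\nn\,(1+\zeta/r_T)^{2.1}\,\bar b_T^2\big]&\lesssim T,\label{cone1}\\
\nu\big[\nn\,(1+\zeta/r_T)^{2.05}\,\bar b_T^2\,\one_{|w|\le2\delta^{0.3}}\big]&\lesssim\delta^cT.\label{cone2}
\end{align}
\end{corollary}

\begin{proof}
Consider a regular path and a time at which $G'\ne0$. By \eqref{regular}, $w$ changes by less than half its size during the next $c\delta^{-0.589}$ units of time. The pair is in contact for a time $O(\delta^{-0.41})$ in this stretch. We need $O(\delta^{-0.081})$ such stretches to cover the contacts in $[0,20T]$. So \eqref{contact} improves to
\[
\tau\lesssim|w(0)|^{-1}+\delta^{-1/2}\one_{\mathcal S}.
\]
We insert this into \eqref{jensen}. By Lemma~\ref{sharp} and \eqref{transfer}, the right side of \eqref{zeta} is $O(r_T)$ in $L^{3.19}(\nu_\C)$. As $2.1/3.19+1/3<1$, H\"older's inequality handles the term $|w(0)|^{-1}$. By \eqref{slowevent} the other term is bounded by
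\[
\delta^{-1/2}d_T^{1.26}(d_T/r_T)^{2.1}\lesssim\delta^{-0.5+0.73-0.18}\le1 .
\]
This proves \eqref{cone1}.

On regular paths, $|w(-t)|\le2\delta^{0.3}$ implies $|w(0)|\le3\delta^{0.3}$. So \eqref{jensen} also gives
\[
\nu\big[\bar b_T^2\one_{|w|\le2\delta^{0.3}}\big]\lesssim T\big(\delta^{0.6}+\delta^{-1/2}d_T^{1.98}\big)\lesssim\delta^{0.6}T .
\]
Interpolation with \eqref{cone1} yields \eqref{cone2}.
\end{proof}

\subsection{Proof of Lemma~\ref{boundary}}

The Dirichlet form controls $\nabla_vh$, since $\nu[\nabla_vh\cdot B\nabla_vh]\le\D(u)\lesssim1$ by \eqref{gnz}. It does not control the velocity average of $h$. Fix a smooth radial probability density $\chi_1$ supported in the unit ball, and let $\bar h(Z,x)=\int\chi_1(v)h\,dv$. The following lemma is proved in the Appendix.

\begin{lemma}\label{average}
For $u=u_l$ we have $\E\int_{|y|\le\delta^{-0.7}}|\bar h|^2\,dx\lesssim1$.
\end{lemma}

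\begin{proof}[Proof of Lemma~\ref{boundary}]
With $\vartheta=-\theta'$ we have $b=b^{\rm slow}+b_T/T$, where
\[
b^{\rm slow}=\frac1{T_0}\int\vartheta(t/T_0)e^{-\lambda t}P_t(G-G')\,dt,\qquad b_T=\int\vartheta(t/T)e^{-\lambda t}P_tG'\,dt .
\]
Irregular paths contribute negligible errors to these functions, in $L^1(\nu)$ and in all the weighted $L^2$ norms below. We discard these errors, since $h$ is bounded. In particular, both functions may be taken to be supported in $|y|\le\delta^{-0.7}$.

\smallskip\noindent\textbf{Step 1: A pairing inequality.}
Let $H=(h-\bar h)\jb v^{-3/2}\sqrt M$. For a set $\Oc$ of states $(Z,z)$ put
\[
\N(\Oc)^2=\E\int\one_\Oc\Big(|\nabla_vH|^2+(1+|w|^{-2})|H|^2\Big)\varpi\,dz ,
\]
and write $\N$ when $\Oc$ is the whole space. We use the Gaussian Poincar\'e inequality
\[
\int|h-\bar h|^2\jb v^{-1}M\,dv\lesssim\int|\nabla_vh|^2\jb v^{-3}M\,dv .
\]
It follows from the usual one on a ball, together with an integration by parts against $\dv(v\jb v^{-3}M)$. Combined with Hardy's inequality it gives $\N\lesssim1$.

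Let $\mathsf t=|y|/|w|$, and define
\[
\Oc_T=\{T/4\le\mathsf t\le8T\},\qquad\|b'\|_*^2=\nu\big[\jb v^3(1+\zeta/r_T)^{2.05}|b'|^2\big].
\]
We claim that every $b'$ supported in $|y|\le\delta^{-0.7}$ satisfies
\begin{equation}\label{pairing}
|\nu[hb']|\lesssim r_T\big(1+\sqrt\Lambda\,\N\big)\|b'\|_* ,
\end{equation}
and that $\N$ may be replaced by $\N(\Oc_T)$ if $b'$ is supported in $\{T/2\le\mathsf t\le4T\}$.

For the part $\bar h$, use Lemma~\ref{average} and $\int(1+\zeta/r_T)^{-2.05}M\,dv\lesssim r_T^2$. For $h-\bar h$, work in each plane of velocities orthogonal to $y$. H\"older's inequality and the bound $\|H\|^2_{L^p(\R^2)}\lesssim p\|H\|^2_{H^1(\R^2)}$, with $p=\Lambda$, give
\[
\int_{\R^2}|H|^2(1+\zeta/r_T)^{-2.05}\lesssim r_T^2\Lambda\,\|H\|^2_{H^1(\R^2)} .
\]
Now integrate over the remaining variables. For the localized statement, first multiply $H$ by a cutoff in $\mathsf t/T$, whose velocity gradient is $O(|w|^{-1})$.

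\smallskip\noindent\textbf{Step 2: Slow pairs.}
We have $\|b^{\rm slow}\|_{L^2(\nu)}\lesssim\delta^{0.615}$. By \eqref{regular}, this function is supported where $|w|\le2\delta^{0.41}$ and $v$ is bounded. The Hardy term in $\N$ and Lemma~\ref{average} then give
\[
|\nu[hb^{\rm slow}]|\lesssim(\delta^{0.41}+\delta^{0.615})\,\delta^{0.615}=o(\delta).
\]

\smallskip\noindent\textbf{Step 3: Picking $T$.}
Let $m_*=\int\theta(t/T_2)P_tG'\,dt$. Then $-\LL^+m_*=G'-b_*/T_2$ with $|b_*|\lesssim\bar b_{T_2}$. By Lemma~\ref{cone}, both $m_*$ and $b_*$ are $O(\sqrt{T_2})$ in $L^2(\nu)$. Also $|\nu[m_*G']|\lesssim\nu_\C[\tau]\lesssim1$. The energy inequality therefore gives
\[
\gamma\,\nu[\nabla_vm_*\cdot B\nabla_vm_*]\lesssim1 .
\]
The sets $\Oc_T$ with $T=100^kT_1\le T_2/100$ are disjoint, and there are at least $c\Lambda$ of them. So for one of these $T$,
\begin{equation}\label{pigeon}
\N(\Oc_T)^2+\gamma\,\nu\big[\one_{\Oc_T}\nabla_vm_*\cdot B\nabla_vm_*\big]\lesssim\Lambda^{-1}.
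\end{equation}

\smallskip\noindent\textbf{Step 4: $\|b_T\|_*=o(\sqrt T)$.}
Suppose that $|w|\ge\delta^{0.3}$ and that the pair is in contact at a time $t\le2T_2$. By \eqref{regular},
\begin{equation}\label{time}
\mathsf t=t\big(1+O(\delta^{0.02})\big)+O(\delta^{-0.3}).
\end{equation}
Hence, on $\{|w|\ge\delta^{0.3}\}$,
\begin{equation}\label{compare}
|m_*|\one_{\Oc_T}\le\bar b_T,\qquad|b_T-\vartheta(\mathsf t/T)m_*|\lesssim\delta^{0.02}\,\bar b_T .
\end{equation}
Consider
\[
q=\big(1-\theta(|w|/\delta^{0.3})\big)\,\vartheta(\mathsf t/T)\,m_*\,\jb v^{-3/2}\sqrt M ,
\]
with norms taken in $L^2(\mu\otimes\varpi\,dz)$. The component of $w$ orthogonal to $y$ has length $\zeta$ and divergence $2$ in $v$. An integration by parts thus gives $\|q\|^2\le\|\zeta q\|\,\|\nabla_vq\|$. By \eqref{cone1}, \eqref{pigeon} and \eqref{compare},
\[
\|\zeta q\|\lesssim r_T\sqrt T=\delta T,\qquad\|\nabla_vq\|\lesssim\delta^{-1}\Lambda^{-1/2}+\delta^{-0.3}\sqrt T .
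\]
So $\|q\|^2\lesssim T\Lambda^{-1/2}$. Together with \eqref{compare} and \eqref{cone2} this shows $\nu[\jb v^{-3}|b_T|^2]=o(T)$. Interpolation with \eqref{cone1} gives $\|b_T\|_*=o(\sqrt T)$.

\smallskip\noindent\textbf{Step 5: Conclusion.}
By \eqref{time}, the part of $b_T$ outside $\{T/2\le\mathsf t\le4T\}$ is supported in $|w|\le\delta^{0.3}$. By \eqref{cone2} its norm $\|\cdot\|_*$ is $O(\delta^{c/2}\sqrt T)$. We apply \eqref{pairing} to this part, and its localized form with \eqref{pigeon} to the rest. We obtain
\[
|\nu[hb_T]|\lesssim r_T\sqrt T\,\big(\sqrt\Lambda\,\delta^{c/2}+o(1)\big)=o(\delta T).\qedhere
\]
\end{proof}

\section{Removal of the noise}\label{sec:remove}

In this section $\phi$, $\eta$ and $\delta$ are fixed, and constants may depend on them. A Laplace moment is an average of moments at fixed times. It therefore suffices to work on a bounded interval $[0,t_*]$ of microscopic time. We will choose the size $L$ of the torus, the height $\alpha$ of the bumps and their radius $r$, in this order.

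\subsection{A jump process}

Let $\A=\{L/5<|x|<L/4\}$, let $N_\A$ be the number of $j$ with $y_j\in\A$, and put $\kappa=\eta/\E N_\A$. For small $\delta$, identity \eqref{gnz} gives $|\A|/2\le\E N_\A\le|\A|$. We also use
\begin{equation}\label{number}
\operatorname{Var}N_\A\lesssim L^3,\qquad\PP(N_\A=0)=O(L^{-p})\quad\text{for all }p .
\end{equation}
The first bound holds because, for small $\delta\int\phi$, the Mayer expansion converges and the truncated pair correlation is integrable uniformly in the volume \cite[Chapter~4]{Ru}. For the second, insert $p$ noninteracting particles into an empty annulus. The available volume is at least $cL^{3p}$.

The \emph{jump process} follows the Newtonian flow for $\phi$, interrupted by collisions. Each pair with $x_i-x_j\in\A$ collides at rate $\pi\kappa\alpha^{-2}|v_i-v_j|$. A collision leaves the positions unchanged. It changes the velocities as in two-body scattering by the potential $\delta\alpha\beta$, with an impact parameter uniform in the unit disc. The measure $\mu$ is stationary, and the stationary process is invariant under time reversal with $v\mapsto-v$. We denote the generator by $\LL_\alpha$.

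\begin{lemma}\label{jump}
As $\alpha\to0$ and then $L\to\infty$, the difference between the moments $\E\prod_lg_l(v_0(t_l))$ for the jump process and for the noisy dynamics tends to zero.
\end{lemma}

\begin{proof}
Given $n$, all particles are exchangeable, so we may average over the choice of the tagged particle. At a time $t$ let
\[
Y(t,Z)=\frac1{n+1}\sum_kc_kY_k(t,Z).
\]
Here $Y_k$ is the expectation, under the noisy dynamics started from $Z$ at time $t$, of the product of the factors $g_l(v_k(t_l))$ with $t_l>t$. The bounded coefficient $c_k$ stands for the product of the earlier factors. We follow $Y$ along the stationary jump process. By Dynkin's formula, the difference of the moments is at most
\begin{equation}\label{dynkin}
\int_0^{t_*}\E\sup_{c}|(\LL_\alpha-\LL)Y|\,dt .
\end{equation}
Since $n$ is conserved, we may apply this for each $n$ separately, and restrict to bounded $n$ when $\alpha\to0$.

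For fixed $n$, the $Y_k$ have bounded derivatives. At relative velocity $w$ the deflection angle is $O(\min(1,\alpha/|w|^2))$, and to leading order it is given by the integral of the force along the straight line. Expand to second order and average over the azimuth. With $a_{ij}=a_\beta(v_i-v_j)$, we find that $\LL_\alpha Y$ converges pointwise, as $\alpha\to0$, to
\[
\LL_0Y=\sum_j\big(v_j\cdot\nabla_{x_j}+F_j\cdot\nabla_j\big)Y+\kappa\delta^2\sum_{i<j}\one_\A(x_i-x_j)\,(\nabla_i-\nabla_j)\cdot a_{ij}(\nabla_i-\nabla_j)Y .
\]
The collision part is dominated by $C_n\sum_{i<j}(1+|v_i-v_j|^{-2})$, which is integrable. So we may replace $\LL_\alpha$ by $\LL_0$ in \eqref{dynkin}.

We next show that for every $i$,
\begin{equation}\label{deriv}
|\nabla_iY|+\Big(\sum_j|\nabla_i\nabla_jY|^2\Big)^{1/2}\le\frac{\Theta(Z)}{n+1},\qquad\|\Theta\|_4\le L^{o(1)} .
\end{equation}
Let $n_*=\max_jn_j$, and let $e$ be a unit vector in the phase space of all particles. For the noisy flow consider
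\[
X_1=\sum_k|\partial_{v_i}z_k(t)|,\qquad X_2=\Big(\sum_k|\partial_ez_k(t)|^2\Big)^{1/2},\qquad X_3=\sum_k|\partial_e\partial_{v_i}z_k(t)| .
\]
The Hessian of the potential energy has row and column sums $O(n_*)$. The noise acts on each particle separately, and its coefficients have bounded derivatives. By It\^o's formula, $X_1^p$ and $X_2^p$ become supermartingales after multiplication by $\exp(-C_p\int_0^tn_*)$. The equation for $X_3$ has the same form, with drift and noise sources of size $O(n_*X_1X_2)$. Together with the Cauchy--Schwarz inequality, this gives the first bound in \eqref{deriv} with
\[
\Theta=C\,\E\Big[\exp\Big(C\int_0^{t_*}n_*\,dt\Big)\,\Big|\,Z\Big].
\]
By Jensen's inequality and stationarity, $\E\Theta^4\lesssim\E e^{Cn_*}$. For every $p$ this is at most $(\E\sum_je^{pCn_j})^{1/p}\le C_pL^{3/p}$, which proves \eqref{deriv}.

Now $\Lc_B=B:\nabla^2+2\dv B\cdot\nabla$, with $B=a_\beta*M$. Hence $(\LL_0-\LL)Y$ consists of the mixed terms $-2\kappa\delta^2\one_\A\,a_{ij}:\nabla_i\nabla_jY$, and of terms with $\nabla_i^2Y$ and $\nabla_iY$ whose coefficients are multiples of
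\[
\kappa\sum_j\one_\A(x_i-x_j)\,a_{ij}-\eta B(v_i)
\]
and of its divergence in $v_i$. The functions $a_\beta$ and $\dv a_\beta$ are $O(|w|^{-1})$ and $O(|w|^{-2})$. Condition on the positions and on $v_i$. For independent centred variables, $\E|\sum\xi_j|^{4/3}\le2\sum\E|\xi_j|^{4/3}$ \cite{BE}. With \eqref{number}, this shows that the coefficients are $O(L^{-3/4})$ in $L^{4/3}$. Also $\kappa(\sum_j|a_{ij}|^2)^{1/2}$ is $O(L^{-3/2})$ in $L^2$. By \eqref{deriv} and exchangeability, \eqref{dynkin} with $\LL_0$ is at most $L^{-3/4+o(1)}$.
\end{proof}

If the pair $(i,j)$ collides at time $t$, we call $\pm(x_i(t)-x_j(t))$ a \emph{site}. A \emph{coincidence} is a visit of some relative position $x_k-x_l$ to a site, during $[0,t_*]$, other than the collision that defines the site. We use the same terms for two independent copies of the process, with the sites of both copies taken together.

\begin{lemma}\label{coincidence}
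As $\alpha\to0$ and then $L\to\infty$, the probability of a coincidence tends to zero, for one copy and for two.
\end{lemma}

\begin{proof}
Let $\bar n$ be the total number of particles, and let $\ell=c/\sqrt{\bar n}$ with $c$ small. We first show that, with high probability, every particle collides in every time interval of length $\ell$.

The collision rate of the tagged particle is $\alpha^{-2}S$, where $S>0$ almost surely on $\{N_\A\ge1\}$. Given the particle numbers, the probability of no collision in an interval of length $\ell/2$ is at most
\[
e^{-1/\alpha}+\PP\Big(\int_0^{\ell/2}S\,dt\le\alpha\Big)\le e^{-1/\alpha}+2\,\PP(S\le4\alpha/\ell),
\]
where we used stationarity. Sum over particles and intervals, and let $\alpha\to0$. The resulting bound is $C\,\E[\bar n^{3/2}\one_{N_\A=0}]$, which tends to zero by \eqref{number}.

We claim that on the remaining event coincidences have probability zero. By time reversal it suffices to consider visits at or after the collision. Each collision reflects the relative velocity in the plane orthogonal to a unit vector $e$. For almost every speed, the deflection angle is an analytic and nonconstant function of the impact parameter in $(0,1)$. So $e$ has an absolutely continuous law. Fix the times and the pairs of all collisions. Then the initial state and the vectors $e$ have an absolutely continuous joint law, and they determine the path. With the vectors $e$ fixed, collisions act as isometries on the velocities. The force has Lipschitz constant $O(\bar n)$.

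Consider a site created at time $t$, and a visit by $(k,l)$ at a time $s>t$. Suppose first that $k$ or $l$ collides in $[t,s)$, and let $t'$ be the last such time. Then $s-t'\le\ell$. Vary the vector $e$ of this collision. The site does not move, and the outgoing velocity $v_k-v_l$ varies with rank two. For such a variation $\partial$,
\[
\partial(x_k-x_l)(s)=(s-t')\Big(\partial(v_k-v_l)(t'+)+O(\bar n\ell^2)\,|\partial(v_k-v_l)(t'+)|\Big).
\]
So $(x_k-x_l)(s)$ also varies with rank two.

Suppose next that neither $k$ nor $l$ collides in $[t,s]$. Then $s-t\le\ell$. Use the state just after time $t$ as a coordinate, and vary $x_k(t)$. The site does not move, and $(x_k-x_l)(s)$ varies with rank three. This also covers a visit by another pair at $s=t$.

In both cases the visits form a set of codimension at least two in the space of parameters and times $s$. Its projection onto the parameters is a null set.
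\end{proof}

\subsection{Proof of Theorem~\ref{remove}}

\begin{proof}
Fix $L$ large, and then $\alpha$ small, according to Lemmas~\ref{jump} and \ref{coincidence}. We also require $3\alpha e^L\le\epsilon$. Let $\Xi$ be a Poisson process of intensity $\kappa\alpha^{-2}r^{-2}$ in the half of $\A$ on one side of a plane through the origin. Put
\[
U(x)=\alpha\sum_{c\in\Xi}\Big[\beta\Big(\frac{x-c}r\Big)+\beta\Big(\frac{x+c}r\Big)\Big].
\]
As $r\to0$, with probability tending to one, there are at most $C\eta\alpha^{-2}r^{-2}$ bumps and no point lies in four of them. Then $U\le3\alpha$, and
\[
\|U\|^2_{H^{1/2}}\le\|U\|_{L^2}\|U\|_{H^1}\le C_0\eta .
\]
Moreover $\|U\|_{L^1}=O(r)$, so the Gibbs measure for $\phi+U$ converges to $\mu$ in total variation. We may thus start the Newtonian dynamics for $\phi+U$ from $\mu$.

We first average over $\Xi$, following \cite{Ga}. A \emph{history} of the jump process consists of the initial state and the times $t_m$, pairs and impact parameters $p_m$ of its collisions. Consider a history without coincidences, whose collisions occur at nonzero relative velocities $w_m$. We construct bumps recursively. Follow the Newtonian dynamics up to time $t_m$, and place a bump so that the colliding pair enters it at that time with impact parameter $rp_m$.

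For almost every history each passage lasts a time $O(r)$, and its effect converges to the two-body scattering. So the Newtonian path converges to the path of the history. As there are no coincidences, for small $r$ these bumps are not met at any other time. The map from the $(t_m,p_m)$ to the centres is triangular, with Jacobian $\prod_mr^2|w_m|\,(1+o(1))$.

This path is the true one provided that no other point of $\Xi$ lies within distance $r$ of the curves $\pm(x_i-x_j)$. The volume of this tube is at most $r^2$ times
\[
\pi\sum_{i<j}\int_0^{t_*}\one_\A(x_i-x_j)\,|v_i-v_j|\,dt+o(1);
\]
overlaps can only reduce it. Hence the lower limit of the density of the history, with respect to $\mu\otimes\prod dt_m\,dp_m$, is at least
\[
\prod_m\big(\kappa\alpha^{-2}|w_m|\big)\,\exp\Big(-\pi\kappa\alpha^{-2}\sum_{i<j}\int_0^{t_*}\one_\A(x_i-x_j)\,|v_i-v_j|\,dt\Big).
\]
This is its density for the jump process, and distinct histories correspond to disjoint events. Apply Fatou's lemma to an observable with values in $[0,1]$, and to one minus this observable. As $r\to0$, the averaged Newtonian moments then agree with those of the jump process, up to a constant times the probability of a coincidence.

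The same argument applies to two independent gases with the same $\Xi$. It shows that the mean square over $\Xi$ of each Newtonian moment is close to the square of the moment of the jump process. By Chebyshev's inequality, for small $r$ most realizations of $\Xi$ give moments close to those of the jump process. We fix one for which the bounds on $U$ also hold. Lemma~\ref{jump} completes the proof.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{deflection}}

\begin{proof}
Let $1\le\tau\le\delta^{-1/2}$. For $i\in\{0,1\}$ and a bounded function $\omega$, put
\[
\Gamma(y,w)=\int_0^\tau\omega(t)\,(t/\tau)^i\,\nabla^{i+1}\phi(y+tw)\,dt .
\]
Let the coefficients $c_j$ depend only on the positions, with $|c_j|\lesssim n_j+n_0$. We claim that
\begin{equation}\label{rosenthal}
\Big\|\sum_{j\ge1}c_j\,\Gamma(y_j,w_j)\Big\|_6\lesssim\sqrt\tau .
\end{equation}
Given the positions and $v_0$, the terms are independent. Averaging over $v$ convolves $\phi$ with a Gaussian of width $t$. Hence, summing over unit cubes $Q$,
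\[
\sum_Q\sup_{y\in Q}\Big|\int\Gamma M\,dv\Big|\lesssim\int_0^\tau(t/\tau)^i\jb t^{-i-1}dt\lesssim1+\log\tau .
\]
Also $|\Gamma|\lesssim I$, where $I(y,w)$ is the time $t\in[0,\tau]$ that $y+tw$ spends in $B_R$. Therefore, for $p=2$ and $p=6$,
\[
\sum_Q\sup_{y\in Q}\int|\Gamma|^pM\,dv\lesssim\tau\int\min(\tau,|w|^{-1})^{p-1}M\,dv\lesssim\tau^{p/2}.
\]
The occupation numbers of the cubes are moderate. So Rosenthal's inequality, followed by Minkowski's inequality over the cubes, gives \eqref{rosenthal}.

Consider the corrector $\Psi=\delta\sum_j\int_0^\tau(1-t/\tau)\nabla\phi(y_j+tw_j)\,dt$. Since $F_0=\delta\sum_j\nabla\phi(y_j)$,
\begin{align*}
\LL(v_0+\Psi)={}&\frac\delta\tau\sum_j\int_0^\tau\nabla\phi(y_j+tw_j)\,dt\\
&+\delta\sum_j\int_0^\tau t(1-t/\tau)\nabla^2\phi(y_j+tw_j)(F_j-F_0)\,dt+\gamma\sum_j\Lc_B^{(j)}(v_0+\Psi).
\end{align*}
We use \eqref{rosenthal} for the first two terms. For the third we use that $\tau^{-1}\sum_jI(y_j,w_j)$ is moderate. In $L^6$ the right side is then $O(\delta\tau^{-1/2}+\delta^2\tau^{3/2}+\delta^3\tau^3)$, and $\|\Psi\|_6\lesssim\delta\sqrt\tau$. The martingale part of $v_0+\Psi$ has quadratic variation of rate $\gamma$ times a moderate variable, because $\delta\tau^2\le1$. With $\tau=\min(t,\delta^{-1/2})$, It\^o's formula gives
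\[
\|v_0(t)-v_0(0)\|_6\lesssim d_t\qquad(t\ge1).
\]
Dyadic chaining bounds the supremum by $\sum_k2^{k/6}d_{2^{-k}T}+T^{1/6}\delta\lesssim d_T$.
\end{proof}

\subsection{Proof of Lemma~\ref{average}}

\begin{proof}
Choose a smooth weight $0<\varkappa(y)\le1$ on the torus with $|\nabla\varkappa|\lesssim\delta^3\varkappa$, $\int\varkappa^2\lesssim\delta^{-9}$, and $\varkappa\ge\frac12$ for $|y|\le\delta^{-1}$. In this proof, norms refer to the product measure $\mu\otimes dx$, or to $\mu\otimes dx\otimes\one_{|v|\le1}dv$ for functions of $v$. We prove by induction on $l$ that also $\|\varkappa h\|\lesssim\Lambda^2/\delta$. For $l=0$ we have $h=0$.

\smallskip\noindent\textbf{Step 1: Weighted gradient bounds.}
Let $\tilde n_j\ge n_j$ be a smooth version of the local particle number, and let
\[
\Omega=\sum_{j\ge0}\varkappa(y_j)^2\exp\big(\tilde n_j+|v_j|^2/8\big).
\]
By Poisson domination, $\E\Omega+\E|\LL\Omega|\lesssim\delta^{-9}$. Since $u$ and $\LL^*u$ are bounded,
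\[
2\gamma\,\E\Big[\Omega\sum_j\nabla_ju\cdot B\nabla_ju\Big]=\E[u^2\LL\Omega]-2\E[\Omega\,u\,\LL^*u]\lesssim\delta^{-9}.
\]
We have
\[
e^{C\delta n_j}\le2+\delta^{20}e^{n_j},\qquad e^{C\delta n_j}n_j^2\jb{v_j}^3\lesssim\Lambda^4+\delta^{20}e^{n_j+|v_j|^2/8}.
\]
By \eqref{gnz}, the factor $e^{C\delta n_j}$ accounts for the weight $\varpi^{-1}$. Using $\D(u)\lesssim1$, we conclude that
\begin{equation}\label{weighted}
\|\varkappa\nabla_vh\|\lesssim1,\qquad\|\varkappa\mathfrak s\|\lesssim\Lambda^2,\qquad\mathfrak s:=\sum_j\nabla\phi(x_j-x)\cdot(\nabla_j-\nabla_v)u^+ .
\end{equation}

\smallskip\noindent\textbf{Step 2: A moment system.}
Let $\mathcal B=\lambda-\LL^*$, acting on $Z$ only. By \eqref{res},
\[
(\mathcal B+v\cdot\nabla_x)(\varkappa h)=\varkappa\big(\gamma\Lc_Bh+\delta\mathfrak s+\lambda(f^+-f)\big)+(w\cdot\nabla\varkappa)h .
\]
With $c_1=\int v_1^2\chi_1$, define
\[
\mathfrak a=\varkappa\bar h,\qquad\mathfrak j=\varkappa\int v\chi_1h\,dv,\qquad\mathfrak p=\varkappa\int(v\otimes v-c_1I)\chi_1h\,dv .
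\]
By Poincar\'e's inequality and \eqref{weighted}, $\|\mathfrak j\|+\|\mathfrak p\|\lesssim1$ and $\|\varkappa h\|\lesssim1+\|\mathfrak a\|$. Testing the equation with $\chi_1$ and $v\chi_1$ gives
\[
\mathcal B\mathfrak a+\dv\mathfrak j=\sigma_0,\qquad\mathcal B\mathfrak j+c_1\nabla\mathfrak a+\dv\mathfrak p=\sigma_1 .
\]
The source $\sigma=(\sigma_0,\sigma_1)$ satisfies
\begin{equation}\label{sigma}
\|\sigma\|\lesssim\delta\Lambda^2+\delta^3\Lambda\|\varkappa h\| .
\end{equation}
Here we used \eqref{weighted} and the induction hypothesis for $f^+-f$. The region $|v_0|>\Lambda$ is negligible since $h$ is bounded.

Take Fourier coefficients in $x$, which lie in $L^2(\mu)$. For $|k|\ge\lambda$ put
\[
J=\frac k{|k|}\cdot\mathfrak j_k,\qquad X=\|\mathfrak j_k\|+\|\mathfrak p_k\|+\frac{\|\sigma_k\|}{|k|}.
\]
The system gives $\|\mathcal B\mathfrak a_k\|\lesssim|k|X$ and $\|\mathcal BJ+ic_1|k|\mathfrak a_k\|\lesssim|k|X$. The Hermitian form $Q(F,F')=\jb{\mathcal BF,F'}+\jb{F,\mathcal BF'}$ is nonnegative. Hence
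\[
|\jb{\mathcal BJ,\mathfrak a_k}|\le\|J\|\,\|\mathcal B\mathfrak a_k\|+Q(J,J)^{1/2}Q(\mathfrak a_k,\mathfrak a_k)^{1/2}\lesssim|k|X\big(X+\|\mathfrak a_k\|\big).
\]
It follows that $\|\mathfrak a_k\|^2\lesssim X(X+\|\mathfrak a_k\|)$, that is, $\|\mathfrak a_k\|\lesssim X$. For $|k|<\lambda$ we use instead $\lambda\|\mathfrak a_k\|\le\|\mathcal B\mathfrak a_k\|$. In both cases
\[
\|\mathfrak a_k\|\lesssim\|\mathfrak j_k\|+\|\mathfrak p_k\|+\frac{\|\sigma_k\|}{\lambda+|k|}.
\]
So $\mathfrak a=\mathfrak a'+\mathfrak a''$, with $\|\mathfrak a'\|\lesssim1$ and $\|(\lambda+|\nabla|)\mathfrak a''\|\lesssim\|\sigma\|$.

\smallskip\noindent\textbf{Step 3: Conclusion.}
Since $\lambda\approx\delta^2$, we get $\|\varkappa h\|\lesssim1+\delta^{-2}\|\sigma\|$. With \eqref{sigma} this gives $\|\varkappa h\|\lesssim\Lambda^2/\delta$, which closes the induction, and $\|\sigma\|\lesssim\delta\Lambda^2$. On a ball of radius $\ell=\delta^{-0.7}$, the Sobolev inequality on the torus and $L\ge\delta^{-2}$ give
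\[
\|\one_{|y|\le\ell}\,\mathfrak a''\|\lesssim\ell\|\nabla\mathfrak a''\|+(\ell/L)^{3/2}\|\mathfrak a''\|\lesssim\ell\|\sigma\|\lesssim1 .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{exchange}}

\begin{proof}
As $\delta\to0$, the kernel $K$ converges in $L^2_y$, uniformly in $v_0$. The velocities $v_j$ are independent and centred. So, up to an arbitrarily small error in $L^2(\mu)$, we may replace $K$ by a smooth kernel that is independent of $\delta$ and compactly supported in $y$. Then $\mathcal E=\sum_je(y_j,v_j,v_0)$, with $\int eM\,dy\,dv=0$. For fixed $\tau$ put
\[
\Psi=\sum_j\int_0^\tau(1-t/\tau)\,e(y_j+tw_j,v_j,v_0)\,dt,\qquad\bar e=\frac1\tau\int_0^\tau e(y+tw,v,v_0)\,dt .
\]
Then $\LL\Psi=-\mathcal E+\sum_j\bar e(y_j,v_j,v_0)+O_\tau(\delta)$ in $L^2(\mu)$. Moreover $\E[u\LL\Psi]=\lambda\E[(u-f)\Psi]=O_\tau(\delta^2)$. By \eqref{gnz}, the first two correlation functions of the untagged particles are $1+O(\delta)$. Hence
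\[
\lim_{\delta\to0}\Big\|\sum_j\bar e(y_j,v_j,v_0)\Big\|_2^2=\int|\bar e|^2M(v)M(v_0)\,dy\,dv\,dv_0 .
\]
This tends to zero as $\tau\to\infty$, since $\|\bar e\|_{L^2_y}\to0$ whenever $w\ne0$.
\end{proof}

\subsection{Proof of Lemma~\ref{laplace}}

\begin{proof}
Let $g$ be one of the test functions, and let $\omega(t)=\|g(V(t))-g(V(0))\|_2$. Let $\mathbf e$ be an independent exponential time with rational rate $s$. As in \eqref{memoryless},
\[
\sup_{t\le1/s}\omega(t)\le(e+1)\,\|g(V(\mathbf e))-g(V(0))\|_2 .
\]
The right side is determined by a Laplace moment and by the marginal $M$. Its limit along the sequence is therefore small for large $s$. So the moments $\E\prod_lg_l(V(t_l))$ are asymptotically equicontinuous in the times. Each limit point is bounded and continuous, and has the same Laplace transform as the corresponding moment of the diffusion. Hence the two are equal. Since all marginals equal $M$, the finite-dimensional distributions converge.
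\end{proof}

\end{document}
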